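\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fZ}{\mathfrak{Z}}
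\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Rank}{\operatorname{Rank}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\kb}[2]{|#1\rangle\langle#2|}

\title{Volume-Independent Entanglement Bounds for Gapped Quantum Spin Systems on Arbitrary Interaction Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\begin{abstract}
We prove that the entanglement entropy of a unique gapped ground state is bounded by a function of the interaction strength across the cut, independently of the volume and of the geometry. The Hamiltonian is only required to be $k$-local, with bounded spin dimension and bounded interaction strength per site. In particular, the known counterexample to the generalized area law, in which a single edge carries unbounded entanglement, has no counterpart on graphs of bounded degree. The function is obtained by compactness, and we do not show that it is linear.

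In finite volume we also construct, without assuming a gap, an effective Hamiltonian on a product of two spaces of volume-independent dimension that reproduces the low-lying eigenvalues across a bottleneck. An example shows that this dimension can have tower-type growth in the parameters. In infinite volume we prove the split property and the entropy bound for every locally unique gapped ground state and every cut of finite interaction strength. The proofs rest on the nuclearity of the $C^*$-algebra generated by the observables and the Hamiltonian of one side of the cut.
\end{abstract}

\section{Introduction}
The main use of energy-truncated Hamiltonians is to bound the entanglement of gapped ground states. The truncation of Arad, Kuwahara, and Landau \cite{AKL} is formulated without a lattice: the interaction is $k$-local with bounded strength per site, and the boundary of a region is measured by the total norm of the terms that cross it. For finite-range interactions, Ukai \cite{Ukai} recently gave a version of its spectral stability that is uniform in the volume and holds in the GNS representation.

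The entanglement bounds derived from such truncations are much less general than the truncation itself, because they depend on low-dimensional geometry. This paper answers the underlying question in the full setting of \cite{AKL}. We show that a spectral gap and a bounded boundary force bounded entanglement, whatever lies on the two sides of the cut.

\subsection{An obstruction from quantum expanders}
The generalized area law is the conjecture that, on any interaction graph, the entropy of a region in a gapped ground state is at most proportional to the number of edges leaving it. Aharonov, Harrow, Landau, Nagaj, Szegedy, and Vazirani \cite{AHLNSV} refuted it in a strong sense. Using quantum expanders, they built gapped Hamiltonians whose ground states have arbitrarily large entropy across a single edge. Thus no function of the boundary bounds the entropy.

One version of their example has spins of unbounded dimension, and the other has vertices of unbounded degree. Neither belongs to the class of \cite{AKL}, and it was not known whether this is essential. The conditions under which a generalized area law holds are described as a fundamental open problem in \cite{SIE}. To our knowledge, no volume-independent bound was available even for two cubes of $\mathbb{Z}^3$, or two expander graphs, joined by one edge.

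\subsection{Nuclearity method and main results}
Our main result is Theorem \ref{thm_main_finite}. It shows that the unbounded resources in \cite{AHLNSV} cannot be removed.

\paragraph{Informal reading of the main estimate.}
Let a $k$-local Hamiltonian on $d$-level spins have interaction strength at most $g$ per site, and a unique ground state with gap at least $\Delta$. If the terms joining a region $L$ to its complement have total norm at most $J$, then
\[
S(L)\leq C(d,k,g,J,\Delta).
\]
The constant depends neither on the number of spins nor on the interaction graph, which may have exponential growth or be complete.
\bigskip

Theorem \ref{thm_rank} is a companion statement that needs no gap. Suppose that a spin system is coupled, through boundedly many of its sites, to an arbitrary second system. Then each side can be cut down to a subspace of volume-independent dimension, while the low-lying eigenvalues move by at most $\varepsilon$. Corollary \ref{cor_degenerate} deduces an entropy bound for degenerate ground spaces. Theorem \ref{thm_main_infinite} gives the split property and the entropy bound in infinite volume.

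The idea is as follows. The quasi-local algebra of one side is nuclear. Since the group of time translations is amenable, the algebra remains nuclear when the resolvent of the Hamiltonian of that side is adjoined. A gap puts the ground-state projection into the $C^*$-algebra generated by the two enlarged sides. Nuclearity identifies this algebra with the spatial tensor product, and this forces the Hilbert space to factorize. To get a uniform constant, we apply the argument to the limit of a hypothetical sequence of counterexamples and transfer the conclusion back.

We stress what is not proved. The argument gives no value for $C$, and it does not show that $C$ is linear in $J$. For a box in $\mathbb{Z}^3$ the volume is already a function of the boundary, so the three-dimensional area law remains open. For the gapless Theorem \ref{thm_rank}, a very large constant is unavoidable: by Appendix \ref{S_tower}, no elementary function of the parameters bounds it.

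\subsection{Relation to previous finite-volume work}
The area law for chains is due to Hastings \cite{Hastings}. It was sharpened in \cite{AKLV}, and extended to degenerate ground spaces in \cite{ALVV} and to long-range chains in \cite{KS}. Abrahamsen \cite{Abrahamsen} treated trees of fractal dimension below two. In two dimensions, the locally gapped frustration-free case was treated in \cite{AAG}, and a recent preprint \cite{OpenAI} proves a linear bound on induced subgraphs of $\mathbb{Z}^2$ from the global gap alone. Kim and Kuwahara \cite{KK} bound the entropy for Kac-normalized power-law interactions by functions that grow with the volume. These results give quantitative information that ours does not, and each uses the particular geometry or form of the couplings.

On general graphs, Anshu, Harrow, and Soleimanifar \cite{AHS} bound the width of the entanglement spectrum, which leaves its location free. The closest result to ours is that of Kim et al.\ \cite{SIE}. They obtain an explicit geometry-free entropy bound, assuming a gapped path to a Hamiltonian whose ground state already has small entanglement. We assume a gap for one Hamiltonian only. Lemma \ref{lem_tail} borrows their device of tracking the sum of the Schmidt coefficients.

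\subsection{Relation to previous infinite-volume work}
Matsui \cite{Matsui13} derived the split property of gapped chains from the area law. For long-range chains, see Liu, Yi, Zhou, and Zou \cite{LYZZ} and the earlier work of Ukai discussed there. We argue in the opposite direction: the split property is proved first, and the entropy bound is deduced from it.

The operator-algebraic ingredients are classical. The conflict between amenability and an isolated invariant vector appears in Connes' work on injective factors \cite{Connes} and in Wassermann's construction of non-exact $C^*$-algebras \cite{Wassermann}. Pisier \cite{Pisier} relates it to quantum expanders. Scholz and Werner \cite{SW} used nuclearity to compare commuting and tensor-product models of bipartite systems. For chains, Matsui \cite{Matsui08} discussed the gap and the split property through Connes' strong stability and Bell inequalities.

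\subsection{Organization of the paper}
Section \ref{S_notation} fixes the setting and proves the abstract splitting lemma. Section \ref{S_finite} contains the finite-volume theorems and the compactness argument. Section \ref{S_infinite} treats infinite systems. Appendix \ref{S_tower} gives the tower-type example.

\section{Notation and general setup}\label{S_notation}
Let $\Gamma$ be a finite or countable set, with no metric, carrying a spin of dimension $d\geq2$ at each site. For $Z\subset\Gamma$, let $\cA_Z$ be the $C^*$-algebra generated by the spins in $Z$. An interaction assigns to each finite set $Z$ an operator $\Phi(Z)=\Phi(Z)^*\in\cA_Z$.

\begin{assumption}\label{ass_interaction}
The interaction has the following two properties:
\begin{itemize}
\item ($k$-local) $\Phi(Z)=0$ whenever $|Z|>k$.
\item (bounded) $\sum_{Z\ni x}\|\Phi(Z)\|\leq g$ for every $x\in\Gamma$.
\end{itemize}
\end{assumption}

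A set $Z$ \emph{crosses} $L\subset\Gamma$ if it meets both $L$ and $L^c$. We put
\[
H_{\partial L}:=\sum_{Z\text{ crosses }L}\Phi(Z),\qquad
|\partial L|_\Phi:=\sum_{Z\text{ crosses }L}\|\Phi(Z)\|.
\]

\begin{remark}
For terms of norm at most one on the vertices and edges of a graph of maximal degree $D$, one can take $k=2$ and $g=D+1$. Then $|\partial L|_\Phi$ is at most the number of edges leaving $L$.
\end{remark}

For $\psi\in\cK_1\otimes\cK_2$, let $p_1(\psi)\geq p_2(\psi)\geq\cdots$ be the squared Schmidt coefficients. We write $\|\psi\|_\wedge:=\sum_i\sqrt{p_i(\psi)}$, which is the trace norm of the coefficient matrix. For a unit vector, $S(\psi):=-\sum_ip_i\log p_i$.

The spectral projections of a self-adjoint operator $H$ are denoted by $E^H(\cdot)$. For a unit vector $\Omega$ and $\Delta>0$, the gap condition is
\begin{equation}\label{eq_gap}
H\Omega=0,\qquad H\geq\Delta\,(I-\kb{\Omega}{\Omega}).
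\end{equation}
For bounded self-adjoint $V$, we call the pair $(H,V)$ \emph{split} if the Hilbert space is $\cK_1\otimes\cK_2$ and
\begin{equation}\label{eq_split}
H=H_1\otimes I+I\otimes H_2+V+a,\qquad \inf\operatorname{spec}H_i=0,\quad a\in\mathbb{R}.
\end{equation}
Together, \eqref{eq_gap} and \eqref{eq_split} imply $|a|\leq\|V\|$.

\subsection{A preliminary lemma on splitting}
A \emph{flow} on a $C^*$-algebra is a pointwise norm-continuous one-parameter group of automorphisms. A $C^*$-algebra is \emph{nuclear} if its algebraic tensor product with any $C^*$-algebra has only one $C^*$-norm. That norm is then the operator norm in the tensor product of any two faithful representations, and it dominates the norm in any commuting pair of representations. We use two published results, neither of which requires separability.
\begin{itemize}
\item[(N)] Matrix algebras over commutative $C^*$-algebras are nuclear, and so are the compact operators. Nuclearity passes to closures of directed unions, to extensions, to crossed products by flows, and to quotients \cite[Sections II.9 and IV.3]{Blackadar}. The statement on quotients is the deep one. It is due to Choi and Effros \cite{CE} and rests on \cite{Connes}.
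\item[(BA)] Let $h$ be self-adjoint and bounded below, and let $\Ad e^{ith}$ preserve a von Neumann algebra $\mathcal{M}$. Then the induced automorphisms of $\mathcal{M}$ are implemented by $e^{ith'}\in\mathcal{M}$ for some self-adjoint $h'\geq0$. This is the Borchers--Arveson theorem \cite[Theorem 3.2.46]{BR}.
\end{itemize}

\begin{lemma}\label{lem_resolvent}
Let $\fB\subset\cB(\cK)$ be a unital nuclear $C^*$-algebra with a flow $\alpha$, and let $\cK'\subset\cK$ be a closed $\fB$-invariant subspace. Let $h\geq0$ be self-adjoint on $\cK'$, with $e^{ith}be^{-ith}=\alpha_t(b)$ on $\cK'$ for all $b\in\fB$. Then the $C^*$-algebra generated by $\fB$ and $(h+1)^{-1}\oplus0$ is nuclear.
\end{lemma}

\begin{proof}
Let $\mathfrak{I}$ be the closed span of the operators $b\,(f(h)\oplus0)$ with $b\in\fB$ and $f\in C_0(\mathbb{R})$. This is the image of the crossed product $\fB\rtimes_\alpha\mathbb{R}$ in the given covariant representation, so it is nuclear by (N). The generated algebra is $\fB+\mathfrak{I}$. It contains $\mathfrak{I}$ as an ideal, and its quotient by $\mathfrak{I}$ is a quotient of $\fB$. Hence (N) applies again.
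\end{proof}

\begin{lemma}\label{lem_split}
Let $\fB\subset\cB(\cK)$ be a unital $C^*$-algebra with cyclic unit vector $\Omega$. Assume that $H$ satisfies \eqref{eq_gap} and that $\Ad e^{itH}$ preserves $\fB$.
\begin{itemize}
\item[(i)] The algebra $\fB$ is irreducible.
\item[(ii)] Assume further that $\fB$ is generated by commuting unital $C^*$-subalgebras $\fB_1,\fB_2$, with $\fB_1$ nuclear. Let $V=V^*\in\fB$ be such that $\Ad e^{it(H-V)}$ restricts to a flow on each $\fB_i$. Then $(H,V)$ is split, with $\fB_1''=\cB(\cK_1)\otimes I$ and $\fB_2''=I\otimes\cB(\cK_2)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i): This part is standard. For $T\in\fB'$ and $b\in\fB$, we have
\[
\langle\Omega,Te^{itH}b\,\Omega\rangle=\langle\Omega,b\,e^{-itH}T\Omega\rangle.
\]
The left side has only nonnegative frequencies and the right side only nonpositive ones. Both are therefore constant, and by \eqref{eq_gap} the constant is $\langle\Omega,T\Omega\rangle\langle\Omega,b\,\Omega\rangle$. Since $\Omega$ is cyclic, $T^*\Omega\in\mathbb{C}\Omega$, and then $T$ is a scalar.

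(ii): By (i), the algebras $\fB_1''$ and $\fB_2''$ are factors. Apply (BA) to $H-V$ and each of them. This gives $H_i$ affiliated with $\fB_i''$, which we normalize by $\inf\operatorname{spec}H_i=0$. The unitary groups generated by $H-V$ and by $H_1+H_2$ induce the same automorphisms of $\fB$. By (i), $H=H_1+H_2+V+a$ for some real $a$.

Let $\fC_i\subset\fB_i''$ be the $C^*$-algebra generated by $\fB_i$ and $(H_i+1)^{-1}$, and let $\fC$ be generated by $\fC_1$ and $\fC_2$. Since $\fB_1''$ is a factor, the map $c_1\otimes c_2\mapsto c_1c_2$ is injective on the algebraic tensor product \cite[Proposition IV.4.20]{Takesaki}. It therefore defines a $C^*$-norm there. By Lemma \ref{lem_resolvent}, $\fC_1$ is nuclear. Hence there is an injective $*$-homomorphism
\[
\Theta:\fC\to\cB(\cK\otimes\cK),\qquad \Theta(c_1c_2)=c_1\otimes c_2.
\]

The algebra $\fC$ contains $e^{-H_1}e^{-H_2}$, and with it the resolvent of $H_1+H_2$. By the Neumann series it contains $(H+\lambda)^{-1}$ for large $\lambda$. The gap then gives $P:=\kb{\Omega}{\Omega}\in\fC$. Choose a unit vector $\Xi$ in the range of the nonzero projection $\Theta(P)$. Applying $\Theta$ to $Pb_1b_2P=\langle\Omega,b_1b_2\Omega\rangle P$ yields
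\[
\langle\Xi,(b_1\otimes b_2)\Xi\rangle=\langle\Omega,b_1b_2\Omega\rangle\qquad(b_i\in\fB_i).
\]
Thus the factor $\fB_1''\,\bar\otimes\,\fB_2''$ acts irreducibly on the cyclic subspace of $\Xi$. It is therefore of type I, and so is $\fB_1''$ \cite[Theorem V.2.30]{Takesaki}. This gives $\cK=\cK_1\otimes\cK_2$ with $\fB_1''=\cB(\cK_1)\otimes I$, and (i) forces $\fB_2''=I\otimes\cB(\cK_2)$.
\end{proof}

\subsection{Two estimates for split systems}
\begin{lemma}\label{lem_energy}
Assume \eqref{eq_gap} and \eqref{eq_split}, with $\|V\|\leq J$. Let $\varrho$ be the tensor product of the two reduced density matrices of $\Omega$. Then
\[
\Tr\varrho H=\Tr\varrho V-\langle\Omega,V\Omega\rangle,\qquad \|H\varrho^{1/2}\|_2\leq6J,
\]
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm.
\end{lemma}

\begin{proof}
The operators $H_1$ and $H_2$ are positive and commute, so
\[
\|H_i\varrho^{1/2}\|_2=\|H_i\Omega\|\leq\|(H_1+H_2)\Omega\|=\|(V+a)\Omega\|\leq2J.
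\]
This gives the inequality. The identity holds because $H-V$ has the same expectation in $\varrho$ as in $\Omega$.
\end{proof}

\begin{lemma}\label{lem_tail}
Let $H=H_1\otimes I+I\otimes H_2+W$, where $H_i\geq0$ and $W=W^*=\sum_jA_j\otimes B_j$ with $\sum_j\|A_j\|\|B_j\|\leq J'$. Assume that $H$ has no spectrum in $(0,\Delta)$, and put $P:=E^H(-\infty,0]$. Assume that each $\psi\in\Ran P$ equals $P\phi$ for some $\phi$ with $\|\phi\|_\wedge\leq\mu\|\psi\|$. Then, with $\kappa:=\Delta/(\Delta+J')$, every unit vector $\psi\in\Ran P$ satisfies
\[
\sum_{i>r}p_i(\psi)\leq4\mu^2r^{-\kappa}\quad(r=1,2,\ldots),\qquad
S(\psi)\leq\log2+8\mu^2(1+\kappa^{-1}).
\]
\end{lemma}

\begin{proof}
For $s\geq0$, choose $\phi$ with $P\phi=e^{sH}\psi$ and $\|\phi\|\leq\|\phi\|_\wedge\leq\mu$. Then $\|e^{-sH}\phi-\psi\|\leq\mu e^{-s\Delta}$. The operators $e^{-tH_1}\otimes e^{-tH_2}$ are contractions for $\|\cdot\|_\wedge$, so the Dyson series in $W$ gives $\|e^{-sH}\phi\|_\wedge\leq\mu e^{sJ'}$. Keeping the $r$ largest Schmidt coefficients of $e^{-sH}\phi$ therefore causes an error of at most $\mu e^{sJ'}r^{-1/2}$. For $s=\log r/(2\Delta+2J')$, both errors equal $\mu r^{-\kappa/2}$. This proves the tail bound.

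For the entropy, compare $(p_i)$ with the probability distribution $1/(i(i+1))$:
\[
S(\psi)\leq\log2+2\sum_ip_i\log i
=\log2+2\sum_{r\geq1}\log\frac{r+1}{r}\sum_{i>r}p_i
\leq\log2+8\mu^2\sum_{r\geq1}r^{-1-\kappa}.\qedhere
\]
\end{proof}

\section{Finite Systems}\label{S_finite}
\subsection{Setup}
Let $\Lambda$ be a finite set of sites, and let $H_\Lambda$ be $\sum_{Z\subset\Lambda}\Phi(Z)$ minus its lowest eigenvalue. For $L\subset\Lambda$, the pair $(H_\Lambda,H_{\partial L})$ is split with respect to $\cH_\Lambda=\cH_L\otimes\cH_{L^c}$. Schmidt coefficients always refer to this factorization.

For the effective Hamiltonian, we allow one side to be arbitrary.

\begin{definition}[Rank-truncated Hamiltonian]\label{def_port}
A \emph{system with a port} is a Hamiltonian
\[
H=H_L\otimes I+I\otimes H_R+V\quad\text{on}\quad\cH_L\otimes\cH_R
\]
of the following kind. The operator $H_L$ is the Hamiltonian of a finite spin system $L$ satisfying Assumption \ref{ass_interaction}. The operator $H_R$ is any self-adjoint operator on any finite-dimensional space $\cH_R$. The coupling $V=V^*$ belongs to $\cA_X\otimes\cB(\cH_R)$ for a set $X\subset L$, called the port.

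For subspaces $\cE_L\subset\cH_L$ and $\cE_R\subset\cH_R$, the \emph{rank-truncated Hamiltonian} $\bar H$ is the compression of $H$ to $\cE_L\otimes\cE_R$. The eigenvalues of $H$ and $\bar H$, with multiplicity, are $\epsilon_0\leq\epsilon_1\leq\cdots$ and $\bar\epsilon_0\leq\bar\epsilon_1\leq\cdots$.
\end{definition}

\subsection{Main Theorem}
\begin{theorem}\label{thm_main_finite}
For all $d,k$ and all $g,J,\Delta>0$, there is a constant $c=c(d,k,g,J,\Delta)>0$ with the following property. Let $\Phi$ satisfy Assumption \ref{ass_interaction} on a finite set $\Lambda$, and let $H_\Lambda$ have a unique ground state $\Omega$ with gap at least $\Delta$. Let $L\subset\Lambda$ satisfy $|\partial L|_\Phi\leq J$.
\begin{itemize}
\item[(i)] We have $p_1(\Omega)\geq c$.
\item[(ii)] With $\kappa:=\Delta/(\Delta+d^{2k}J)$, we have
\[
\sum_{i>r}p_i(\Omega)\leq\frac{4}{c}\,r^{-\kappa}\quad(r=1,2,\ldots),\qquad
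S(\Omega)\leq\log2+\frac{8}{c}\,(1+\kappa^{-1}).
\]
\end{itemize}
\end{theorem}

The number of crossing terms is not restricted here, only their total norm.

\begin{theorem}\label{thm_rank}
For all $d,k,n,m$ and all $g,J,E,\varepsilon>0$, there is a constant $K$ with the following property. Consider any system with a port such that $|X|\leq n$, $\|V\|\leq J$, and $\epsilon_m\leq\epsilon_0+E$. Then there are subspaces $\cE_L,\cE_R$ of dimension at most $K$ for which
\[
\epsilon_j\leq\bar\epsilon_j\leq\epsilon_j+\varepsilon\qquad(0\leq j\leq m).
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm_rank} assumes no gap, and $\varepsilon$ is an error in the total energy, not in the energy density. The truncations of \cite{AKL,Ukai} reduce the norm of the Hamiltonian and keep the Hilbert space. Here the Hilbert space of each side is reduced to bounded dimension.
\end{remark}

\begin{corollary}\label{cor_degenerate}
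In the setting of Theorem \ref{thm_rank}, assume also that $\epsilon_{m+1}\geq\epsilon_m+\Delta$. Then every unit vector $\psi\in\Ran E^H(-\infty,\epsilon_m]$ satisfies $S(\psi)\leq C(d,k,n,m,g,J,E,\Delta)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm_rank} with $\varepsilon=\Delta/(4m+4)$. Let $P$ and $\bar P$ project onto the first $m+1$ eigenvectors of $H$ and $\bar H$. Since $P(H-\epsilon_m)\leq0$, we have
\[
\Delta\Tr\bar P(I-P)\leq\Tr\bar P(H-\epsilon_m)-\Tr P(H-\epsilon_m)\leq(m+1)\varepsilon.
\]
Hence $\|(I-P)\bar P\|\leq1/2$. So $P$ maps $\Ran\bar P$ onto $\Ran P$, with inverse of norm at most $2$. Every $\phi\in\Ran\bar P$ satisfies $\|\phi\|_\wedge\leq\sqrt K\|\phi\|$.

Shift $H_L$ and $H_R$ to have lowest eigenvalue zero, so that $|\epsilon_m|\leq J+E$, and expand $V$ in matrix units of $\cA_X$. Then Lemma \ref{lem_tail} applies to $H-\epsilon_m$, with $\mu=2\sqrt K$ and $J'=d^{2n}J+J+E$.
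\end{proof}

\subsection{Lemmas and Proof of Theorem \ref{thm_main_finite}}\label{SS_limit}
Consider a sequence of systems $(\Lambda_\nu,\Phi_\nu)$, $\nu\in\mathbb{N}$, satisfying Assumption \ref{ass_interaction} with common $d,k,g$. Write $H_\nu:=H_{\Lambda_\nu}$. All limits in $\nu$ are taken along a fixed free ultrafilter. Let $\fQ$ be the $C^*$-algebra of bounded sequences $b_\nu\in\cA_{\Lambda_\nu}$, modulo those with $\lim\|b_\nu\|=0$.

We call a sequence \emph{few-body}, with parameters $(q,C)$, if it has a decomposition
\[
b_\nu=\sum_{|Z|\leq q}b_\nu(Z),\qquad b_\nu(Z)\in\cA_Z,\qquad \sum_Z\|b_\nu(Z)\|\leq C.
\]
The empty set is allowed and contributes a scalar. The \emph{load} of a site $x$ is $\sum_{Z\ni x}\|b_\nu(Z)\|$. The sequence is \emph{diffuse} if it has such a decomposition whose largest load tends to zero. Both classes are closed under sums, products, and adjoints. Let $\fB$ and $\fZ$ be their respective closures in $\fQ$.

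A \emph{window} is a sequence $F=(F_\nu)$ of sets $F_\nu\subset\Lambda_\nu$ of bounded cardinality. The bounded sequences $b_\nu\in\cA_{F_\nu}$ define a full matrix algebra $\cA_F\subset\fB$. This is where the bound on the spin dimension enters. Windows are directed by inclusion.

\begin{lemma}\label{lem_algebra}
\begin{itemize}
\item[(i)] The algebra $\fZ$ is central in $\fB$, and the union of the algebras $\operatorname{span}(\cA_F\fZ)$ is dense in $\fB$. In particular, $\fB$ is nuclear.
\item[(ii)] The automorphisms $\Ad e^{itH_\nu}$ induce a flow $\alpha$ on $\fB$. For few-body $b$, the sequence $[H_\nu,b_\nu]$ is few-body.
\end{itemize}
\end{lemma}

By (ii), the maps $t\mapsto e^{itH_\nu}b_\nu e^{-itH_\nu}$ are Lipschitz uniformly in $\nu$ when $b$ is few-body. Time integrals of such expressions, and of their products, therefore commute with the limit in $\nu$.

Suppose now that each system comes with a ground state $\Omega_\nu$ and a region $L_\nu$ as in Theorem \ref{thm_main_finite}, with common $J$ and $\Delta$. Then $V:=(H_{\partial L_\nu})$ is few-body. Let $\fB_L,\fB_{L^c}\subset\fB$ be defined like $\fB$, with $L_\nu$ or $L_\nu^c$ in place of $\Lambda_\nu$. Let $\varrho_\nu$ be the product of the two reduced density matrices of $\Omega_\nu$. We define two states on $\fB$ by
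\[
\omega(b):=\lim\langle\Omega_\nu,b_\nu\Omega_\nu\rangle,\qquad
\tau(b):=\lim\Tr\varrho_\nu b_\nu.
\]
Let $(\cK,\pi,\Omega)$ be the GNS triple of $\omega$. Since $\omega$ is $\alpha$-invariant, the formula $e^{itH}\pi(b)\Omega=\pi(\alpha_t(b))\Omega$ defines a self-adjoint operator $H$.

\begin{lemma}\label{lem_limit}
The operator $H$ satisfies \eqref{eq_gap}, and $\pi$ is irreducible. The pair $(H,\pi(V))$ is split, with $\pi(\fB_L)$ acting on $\cK_1$ and $\pi(\fB_{L^c})$ acting on $\cK_2$.
\end{lemma}

\begin{lemma}\label{lem_product}
Let $\varrho$ be the product of the two reduced density matrices of $\Omega\in\cK_1\otimes\cK_2$. Then $\tau(b)=\Tr\varrho\,\pi(b)$ for every $b\in\fB$.
\end{lemma}

These three lemmas are proved in Subsections \ref{SS_algebra} and \ref{SS_product}. They do not yet bound the entanglement of $\Omega_\nu$, since entanglement could be invisible to few-body observables. We exclude this by an energy argument: a fixed number of operators found in the limit will cool the product state $\varrho_\nu$ below the gap.

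\begin{proof}[Proof of Theorem \ref{thm_main_finite}]
Part (ii) follows from (i) and Lemma \ref{lem_tail}. Indeed, the leading Schmidt term of $\Omega$ gives $\mu=c^{-1/2}$. Expanding each crossing term in matrix units of $\cA_{Z\cap L}$ shows that $W=H_{\partial L}+a$ has a decomposition of total norm at most $d^{2k-2}J+J\leq d^{2k}J$.

If (i) fails, there is a sequence as above with
\begin{equation}\label{eq_contra}
\|\varrho_\nu\|=p_1(\Omega_\nu)^2\to0.
\end{equation}
Apply Lemma \ref{lem_energy} to each finite system and to the limit. With Lemma \ref{lem_product}, it gives
\begin{equation}\label{eq_same_energy}
\lim\Tr\varrho_\nu H_\nu=\tau(V)-\omega(V)=\Tr\varrho H=:e_0.
\end{equation}

\emph{Cooling in the limit.} Fix $\eta>0$. Choose $M>0$, and then orthonormal vectors $\xi_1,\ldots,\xi_N\in\Ran E^H[0,M]$, so that $Q:=\sum_i\kb{\xi_i}{\xi_i}$ satisfies $\|(I-Q)\varrho^{1/2}\|_2\leq\eta$. By Lemma \ref{lem_energy},
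\[
\operatorname{Re}\Tr\varrho\,QH\geq e_0-6J\eta.
\]
Put $t_i:=\kb{\Omega}{\xi_i}$, so that $\sum_it_i^*t_i=Q$. Let $f$ be a Schwartz function such that $\hat f(x):=\int f(s)e^{isx}ds$ equals $1$ on $[-M,0]$. Then
\[
\int f(s)\,e^{isH}t_ie^{-isH}ds=t_i,\qquad
i\int f'(s)\,e^{isH}t_ie^{-isH}ds=-t_iH.
\]
For few-body sequences $b_1,\ldots,b_N$, define
\[
T_{i,\nu}:=\int f(s)\,e^{isH_\nu}b_{i,\nu}e^{-isH_\nu}ds,\qquad
D_{i,\nu}:=[H_\nu,T_{i,\nu}],\qquad
Y_\nu:=\sum_iT_{i,\nu}^*T_{i,\nu}.
\]
These represent the elements $T_i=\int f(s)\alpha_s(b_i)ds$, $D_i=i\int f'(s)\alpha_s(b_i)ds$, and $Y$ of $\fB$.

Since $\pi$ is irreducible, Kaplansky's density theorem provides few-body $b_i$ such that $\pi(b_i)\to t_i$ boundedly in the strong-$*$ topology. Such convergence is uniform on compact sets of vectors, so it survives the time integrals. Thus $\pi(T_i)\to t_i$ and $\pi(D_i)\to-t_iH$ in the same sense. By Lemma \ref{lem_product}, we can fix the $b_i$ so that
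\begin{equation}\label{eq_cool}
\tau\bigl((I-Y)^2\bigr)\leq4\eta^2,\qquad
\operatorname{Re}\sum_i\tau(T_i^*D_i)\leq-e_0+7J\eta.
\end{equation}

\emph{Cooling in finite volume.} We use the identity
\[
\sum_iT_{i,\nu}^*H_\nu T_{i,\nu}=\sum_iT_{i,\nu}^*D_{i,\nu}+H_\nu-(I-Y_\nu)H_\nu.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem_energy}, the expectation of the last term in $\varrho_\nu$ is at most $6J\,(\Tr\varrho_\nu(I-Y_\nu)^2)^{1/2}$ in absolute value. Hence \eqref{eq_same_energy} and \eqref{eq_cool} give
\[
\lim\sum_i\Tr\varrho_\nu T_{i,\nu}^*H_\nu T_{i,\nu}\leq19J\eta,\qquad
\lim\Tr\varrho_\nu Y_\nu\geq1-2\eta.
\]
The gap implies $\kb{\Omega_\nu}{\Omega_\nu}\geq I-H_\nu/\Delta$. Therefore
\[
\lim\sum_i\langle T_{i,\nu}^*\Omega_\nu,\varrho_\nu T_{i,\nu}^*\Omega_\nu\rangle\geq1-2\eta-\frac{19J\eta}{\Delta},
\]
which is positive for small $\eta$. The sum on the left is at most $\|\varrho_\nu\|\sum_i\|T_{i,\nu}\|^2$, and this tends to zero by \eqref{eq_contra}. The contradiction proves (i).
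\end{proof}

\subsection{Proof of Lemma \ref{lem_algebra}}\label{SS_algebra}
\begin{proof}
(i): Let $b$ be few-body with parameters $(q,C)$. If $z$ is diffuse, then $\|[z_\nu,b_\nu]\|$ is at most $2qC$ times the largest load of $z_\nu$. Hence $\fZ$ is central.

List the sites in order of decreasing load for $b_\nu$. Let $w_{\nu,1}\geq w_{\nu,2}\geq\cdots$ be the loads, padded with zeros. Their sum is at most $qC$. So $w_{\nu,s}\leq qC/s$, and the limits $w_s:=\lim w_{\nu,s}$ are summable. Given $\eta>0$, fix $r$ with $\sum_{s>r}w_s<\eta$. Let $r_\nu$ be the largest integer in $[r,r+\nu]$ with
\[
\sum_{r<s\leq r_\nu}w_{\nu,s}\leq\eta.
\]
For each fixed $r'>r$, the limit of $\sum_{r<s\leq r'}w_{\nu,s}$ is smaller than $\eta$. Hence $\lim r_\nu=\infty$.

Delete from $b_\nu$ every term containing a site whose position in the list lies in $(r,r_\nu]$. This changes $b_\nu$ by at most $\eta$ in norm. Let $F_\nu$ consist of the first $r$ sites. Expand each remaining term in matrix units of $\cA_{F_\nu}$:
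\[
b_\nu(Z)=\sum_{i,j}e_{ij}\,b_\nu^{ij}(Z),\qquad b_\nu^{ij}(Z)\in\cA_{Z\setminus F_\nu},\qquad\|b_\nu^{ij}(Z)\|\leq\|b_\nu(Z)\|.
\]
For fixed $i,j$, the sum of the operators $b_\nu^{ij}(Z)$ has all loads at most $qC/r_\nu$, so it is diffuse. Thus $b$ lies within $\eta$ of $\operatorname{span}(\cA_F\fZ)$. These spans are matrix algebras over $\fZ$ and form a directed family, so $\fB$ is nuclear by (N).

(ii): By Assumption \ref{ass_interaction}, $[H_\nu,b_\nu]$ is few-body with parameters $(q+k,2gqC)$. The $m$-fold commutator is therefore few-body, with norm at most $C(2g)^m\prod_{i<m}(q+ik)$. So the Taylor series of $e^{itH_\nu}b_\nu e^{-itH_\nu}$ converges uniformly in $\nu$ for $|t|<1/(2gk)$. For these $t$, the element $\alpha_t(b)$ belongs to $\fB$ and is continuous in $t$. The interval does not depend on $b$, and each $\alpha_t$ is isometric. The claim follows by density and the group law.
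\end{proof}

\subsection{Proofs of Lemmas \ref{lem_limit} and \ref{lem_product}}\label{SS_product}
\begin{proof}[Proof of Lemma \ref{lem_limit}]
Let $f$ be a Schwartz function whose transform $\hat f$ vanishes on $[\Delta,\infty)$. Then $\hat f(H_\nu)=\hat f(0)\kb{\Omega_\nu}{\Omega_\nu}$. Passing to the limit gives
\[
\int f(t)\,\omega(b^*\alpha_t(b))\,dt=\hat f(0)|\omega(b)|^2
\]
for few-body $b$. Hence $\hat f(H)=\hat f(0)\kb{\Omega}{\Omega}$ for all such $f$, which is \eqref{eq_gap}.

By Lemma \ref{lem_split}(i), $\pi$ is irreducible. Thus $\pi(z)=\omega(z)I$ for $z\in\fZ$, and Lemma \ref{lem_algebra}(i) shows that
\begin{equation}\label{eq_dense}
\textstyle\bigcup_F\pi(\cA_F)\ \text{is norm dense in}\ \pi(\fB).
\end{equation}
Each $\cA_F$ is the tensor product of its parts in $L$ and in $L^c$. So $\pi(\fB)$ is generated by the commuting algebras $\pi(\fB_L)$ and $\pi(\fB_{L^c})$. The first is nuclear, by (N) and Lemma \ref{lem_algebra}(i) applied to the sets $L_\nu$.

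By Lemma \ref{lem_algebra}(ii), the decoupled Hamiltonians $H_\nu-V_\nu$ induce flows on $\fB_L$ and $\fB_{L^c}$. The Dyson series of $e^{it(H_\nu-V_\nu)}e^{-itH_\nu}$ converges uniformly in $\nu$. It defines an element of $\fB$ whose image under $\pi$ is $e^{it(H-\pi(V))}e^{-itH}$. Hence $H-\pi(V)$ implements the two decoupled flows, and Lemma \ref{lem_split}(ii) applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_product}]
Put $\tau'(b):=\Tr\varrho\,\pi(b)$. On each $\cA_F$, both $\tau$ and $\tau'$ equal the product of the restrictions of $\omega$ to the two sides. It remains to treat $\fZ$.

Given $\eta>0$, we claim that there is a window $F$ such that
\begin{equation}\label{eq_far}
|\tau(b)-\omega(b)|\leq\eta\|b\|\qquad\text{for all windows $F'$ disjoint from $F$ and all }b\in\cA_{F'}.
\end{equation}
Otherwise, for every $F$ there is a contraction $b_F$ that commutes with $\cA_F$ and satisfies $|\tau'(b_F)-\omega(b_F)|>\eta$. A weak-$*$ cluster point of the net $\pi(b_F)$ commutes with $\pi(\fB)$ by \eqref{eq_dense}, so it is a scalar. The normal states given by $\varrho$ and $\Omega$ agree on scalars, which is a contradiction.

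Let $z$ be diffuse with parameters $(q,C)$. The terms of $z_\nu$ that meet $F_\nu$ have total norm tending to zero. Among the other nonzero terms, choose one for which the ratio
\[
\bigl|\Tr\varrho_\nu z_\nu(Z)-\langle\Omega_\nu,z_\nu(Z)\Omega_\nu\rangle\bigr|\big/\|z_\nu(Z)\|
\]
is within $1/\nu$ of its supremum. If there is no such term, take the zero operator with empty support. The chosen supports form a window disjoint from $F$, so the limit of the supremum is at most $\eta$ by \eqref{eq_far}. Hence $|\tau(z)-\omega(z)|\leq C\eta$.

Since $\eta$ is arbitrary, $\tau=\omega$ on $\fZ$. In particular, $\tau$ is multiplicative on $\fZ$. The Cauchy--Schwarz inequality then gives $\tau(bz)=\tau(b)\omega(z)=\tau'(bz)$ for $b\in\cA_F$ and $z\in\fZ$. By Lemma \ref{lem_algebra}(i), $\tau=\tau'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_rank}}
\begin{proof}
The bound $\epsilon_j\leq\bar\epsilon_j$ is the min--max principle. Suppose that the upper bound fails. Then for each $\nu$ there is a system $H_\nu=H_{L,\nu}+H_{R,\nu}+V_\nu$ with the given parameters for which no subspaces of dimension at most $\nu$ suffice. Shift $H_{L,\nu}$ and $H_{R,\nu}$ to have lowest eigenvalue zero. For $j\leq m$, the eigenvalues $\epsilon_{\nu,j}$ lie in $[-J,J+E]$. Let $\epsilon_{\infty,j}$ be their limits.

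\emph{The limit algebras.} Let $\cK_L$, $\cK_R$, and $\cK$ be the Hilbert-space ultraproducts of $\cH_{L,\nu}$, $\cH_{R,\nu}$, and $\cH_{L,\nu}\otimes\cH_{R,\nu}$. These consist of bounded sequences of vectors modulo null sequences. The corresponding ultraproducts $\fQ_L$, $\fQ_R$, and $\fQ$ of the full operator algebras act faithfully on them. The space $\cK_0:=\cK_L\otimes\cK_R$ is naturally a subspace of $\cK$. A rank-one operator $\kb{\xi}{\zeta}$ is represented by the sequence $\kb{\xi_\nu}{\zeta_\nu}$, so $\fQ_L$ and $\fQ_R$ contain the compact operators.

Let $r_L:=((H_{L,\nu}+1)^{-1})\in\fQ_L$. Let $\cK_L'$ be the closure of its range, and put $h_L:=r_L^{-1}-1$ on $\cK_L'$. By continuous functional calculus,
\begin{equation}\label{eq_calculus}
(f(H_{L,\nu}))=f(h_L)\oplus0\qquad(f\in C_0[0,\infty)).
\end{equation}
Consequently $(e^{itH_{L,\nu}})$ acts as $e^{ith_L}$ on $\cK_L'$. Define $\cK_R'$ and $h_R$ in the same way.

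Let $\fB_L\subset\fQ_L$ be the closure of the few-body sequences. For few-body $b$, the sequence $b':=([H_{L,\nu},b_\nu])$ is bounded, and $b\,r_L=r_L(b+b'r_L)$. Thus $\cK_L'$ is $\fB_L$-invariant. By Lemmas \ref{lem_algebra} and \ref{lem_resolvent} and by (N), the $C^*$-algebra $\fC$ generated by $\fB_L$, $r_L$, and the compact operators on $\cK_L$ is nuclear.

Let $\fD\subset\fQ$ be generated by the commuting copies of $\fC$ and $\fQ_R$. It leaves $\cK_0$ invariant, and it acts there by the tensor product of two faithful representations. Nuclearity therefore gives
\begin{equation}\label{eq_norm}
\lim\|D_\nu\|=\bigl\|D|_{\cK_0}\bigr\|\qquad(D\in\fD).
\end{equation}

\emph{The limit Hamiltonian.} Expansion in matrix units of the port shows that $V=(V_\nu)\in\fD$. The operator $(H_{L,\nu}+H_{R,\nu}+2J)^{-1}$ is a fixed continuous function on $[0,1]$ of $e^{-H_{L,\nu}}\otimes e^{-H_{R,\nu}}$. By the Neumann series, $G_\nu:=(H_\nu+2J)^{-1}$ defines an element $G\in\fD$, and
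\[
G|_{\cK_0}=(H_\infty+2J)^{-1}\oplus0,\qquad H_\infty:=h_L\otimes I+I\otimes h_R+V'.
\]
Here $H_\infty$ acts on $\cK_L'\otimes\cK_R'$, and $V'$ is the compression of $V$ to this space.

Let $F=\sum_{i=1}^j\kb{\xi_i}{\zeta_i}$, with all vectors in the algebraic tensor product of $\cK_L$ and $\cK_R$. Then $F\in\fD$, and $F$ is represented by operators of rank at most $j$. By \eqref{eq_norm},
\[
\bigl\|(G-F)|_{\cK_0}\bigr\|=\lim\|G_\nu-F_\nu\|\geq(\epsilon_{\infty,j}+2J)^{-1}.
\]
By density, this holds for every operator $F$ of rank at most $j$ on $\cK_0$. It follows that
\[
\Rank E^{H_\infty}(-\infty,\epsilon_{\infty,j}+\varepsilon/2)\geq j+1\qquad(0\leq j\leq m),
\]
because otherwise the corresponding spectral part of $G|_{\cK_0}$ would violate the inequality.

\emph{Return to finite volume.} Finite sums of products of bounded-energy vectors form a core for $H_\infty$. Hence, for some $M$, there are finite-dimensional spaces $\cE_L\subset\Ran E^{h_L}[0,M]$ and $\cE_R\subset\Ran E^{h_R}[0,M]$ on whose product the compression of $H_\infty$ has $j$-th eigenvalue below $\epsilon_{\infty,j}+\varepsilon/2$, for all $j\leq m$.

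Let $\chi$ be a real continuous function of compact support that equals $1$ on $[0,M]$. Represent each vector $\xi$ of an orthonormal basis of $\cE_L$ by $\chi(H_{L,\nu})\xi_\nu$, and do the same for $\cE_R$. By \eqref{eq_calculus}, the inner products of these vectors converge to those of the basis. Likewise, the matrix elements of $H_\nu$ between their products converge to those of $H_\infty$. So subspaces of fixed dimension satisfy the conclusion for arbitrarily large $\nu$, a contradiction.
\end{proof}

\section{Infinite Systems}\label{S_infinite}
\subsection{Setup}
Let $\Gamma$ be countable, and let $\Phi$ satisfy Assumption \ref{ass_interaction}. For local $A$, put $\delta(A):=\sum_Z[\Phi(Z),A]$. The closure of $i\delta$ generates a flow $\alpha^\Gamma$ on $\cA_\Gamma$ \cite[Theorem 6.2.4]{BR}. For an invariant state $\omega$ with GNS triple $(\cH_\omega,\pi_\omega,\Omega)$, define $H_\omega$ by $e^{itH_\omega}\pi_\omega(A)\Omega=\pi_\omega(\alpha_t^\Gamma(A))\Omega$.

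\begin{assumption}\label{ass_state}
The state $\omega$ is a locally unique ground state with gap $\Delta$, that is, $H_\omega$ and $\Omega$ satisfy \eqref{eq_gap}.
\end{assumption}

The dynamics may have other ground states, and no finite-volume Hamiltonian is assumed to be gapped.

\subsection{Main Theorem}
\begin{theorem}\label{thm_main_infinite}
Under Assumptions \ref{ass_interaction} and \ref{ass_state}, let $L\subset\Gamma$ be any finite or infinite set with $|\partial L|_\Phi\leq J$.
\begin{itemize}
\item[(i)] The state has the split property: $\cH_\omega=\cK_1\otimes\cK_2$, with
\[
\pi_\omega(\cA_L)''=\cB(\cK_1)\otimes I,\qquad\pi_\omega(\cA_{L^c})''=I\otimes\cB(\cK_2).
\]
\item[(ii)] There is a constant $c>0$, depending only on $d,k,g,J,\Delta$, such that $\Omega\in\cK_1\otimes\cK_2$ satisfies all the bounds of Theorem \ref{thm_main_finite}.
\end{itemize}
\end{theorem}

\begin{remark}
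Part (i) uses Assumption \ref{ass_interaction} only to define the dynamics. Its proof applies to any dynamics obtained from a flow on $\cA_L$ and a flow on $\cA_{L^c}$ by adding a self-adjoint perturbation in $\cA_\Gamma$. In particular, it needs no Lieb--Robinson bound.
\end{remark}

\subsection{Proof of Theorem \ref{thm_main_infinite}}
\begin{proof}
(i): The sum defining $H_{\partial L}$ converges in $\cA_\Gamma$. The interaction without the crossing terms generates a flow that preserves $\cA_L$ and $\cA_{L^c}$. Its generator differs from that of $\alpha^\Gamma$ by the inner derivation $-i[H_{\partial L},\,\cdot\,]$. It is therefore implemented by $H_\omega-\pi_\omega(H_{\partial L})$ \cite[Section 5.4.1]{BR}. Since $\pi_\omega(\cA_L)$ is nuclear, Lemma \ref{lem_split}(ii) proves (i). It also shows that $(H_\omega,\pi_\omega(H_{\partial L}))$ is split.

(ii): By (i), Lemmas \ref{lem_energy} and \ref{lem_tail} apply to each infinite system. It remains to exclude a sequence $(\Gamma_\nu,\Phi_\nu,\omega_\nu,L_\nu)$ with $p_1(\Omega_\nu)\to0$. We run the argument of Subsections \ref{SS_limit}--\ref{SS_product}, with $\cA_{\Gamma_\nu}$ acting in the GNS representation and with $H_\nu:=H_{\omega_\nu}$. Finiteness of the volume was used there in three places.

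First, the loads were listed in decreasing order. This is still possible for the nonzero loads, because they are summable.

Second, we took commutators with $H_\nu$. A few-body operator is now an absolutely convergent sum, and so is its termwise commutator with the interaction. It therefore lies in the domain of the closure of $\delta$. The estimates in Lemma \ref{lem_algebra}(ii) are unchanged.

Third, we took the expectation of an identity involving $H_\nu T_{i,\nu}$. The time averages $T_{i,\nu}$ preserve the domain of $H_\nu$, and $[H_\nu,T_{i,\nu}]=D_{i,\nu}$ on it. By Lemma \ref{lem_energy}, this domain contains the range of $\varrho_\nu^{1/2}$, and $H_\nu\varrho_\nu^{1/2}$ is Hilbert--Schmidt. So the identity can be multiplied by $\varrho_\nu^{1/2}$ on both sides and traced.

The contradiction is then reached as before.
\end{proof}

\appendix
\section{A Counterexample to an Elementary Bound on the Rank}\label{S_tower}
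Put $\operatorname{tow}(0):=1$ and $\operatorname{tow}(\ell+1):=2^{\operatorname{tow}(\ell)}$.

\begin{proposition}\label{prop_tower}
There is a constant $C$ such that, for every $\ell\geq2$, some system with a port has $d=2$, $k=8$, $g=1$, $\|V\|\leq1$, $|X|\leq C\ell$, and the following property. Every unit vector with energy below $\epsilon_0+2^{-C\ell}$ has Schmidt rank greater than $\operatorname{tow}(\ell)$.
\end{proposition}

We claim no gap for these systems, so the proposition says nothing about the constant in Theorem \ref{thm_main_finite}. The construction combines the entanglement test of \cite{AHLNSV}, Kitaev's clock \cite{KSV}, and tree-routed memory access \cite{GLM}. The use of tested entanglement to generate a shared random address is borrowed from the introspection technique of Natarajan and Wright \cite{NW}.

Fix $K:=\operatorname{tow}(\ell)$. A \emph{tester of type} $(n,\lambda,\eta)$, with $\lambda\geq2$ and $\eta\leq1$, is a system with a port of size $n$, with $d=2$, $k=8$, $g=1$, $H_R=0$, and $0\leq V\leq I$, such that:
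\begin{itemize}
\item[(a)] all terms of $H_L$ are positive, and those meeting the port act on at most $7$ qubits;
\item[(b)] $H_L+V$ has a nonzero kernel;
\item[(c)] some operator $Y$ on $\cH_L$ satisfies $0\leq Y\leq I$ and $Y\leq\lambda H_L$, and $\langle\psi,(Y+V)\psi\rangle\geq\eta\|\psi\|^2$ for all $\psi$ of Schmidt rank at most $K$.
\end{itemize}
In a tester, $\epsilon_0=0$, and unit vectors of Schmidt rank at most $K$ have energy at least $\eta/\lambda$.

\begin{lemma}\label{lem_step}
There is an absolute constant $C_0$ with the following properties.
\begin{itemize}
\item[(i)] From a tester of type $(n,\lambda,\eta)$ one obtains a tester of type $(n',\lambda',\eta/C_0)$, with $n'\leq n+C_0$ and $\lambda'\leq C_0(n+\log_2\lambda)^{C_0}$.
\item[(ii)] There is a tester with $n\leq C_0$, $\lambda\leq C_0(\log_2K)^{C_0}$, and $\eta=1/C_0$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop_tower}]
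Start from (ii) and apply (i) $2\ell$ times. The port size stays $O(\ell)$, and two consecutive steps replace $\lambda$ by at most $\max\{\log_2\lambda,\ell^{O(1)}\}$. At the end, $\lambda\leq\ell^{O(1)}$ and $\eta=C_0^{-2\ell-1}$. Hence $\eta/\lambda\geq2^{-O(\ell)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_step}]
The zig-zag construction of quantum expanders \cite{BST} provides a control register $S$ of fixed size and a constant $\theta<1$ with the following property. For each multiple $N$ of a fixed integer, there is a circuit $U=\sum_s\kb{s}{s}_S\otimes U_s$ of $N^{O(1)}$ two-qubit gates, with $U_s$ acting on $N$ qubits, such that
\[
\bigl\|\operatorname{avg}_sU_s\otimes\overline{U_s}-\kb{\phi}{\phi}\bigr\|\leq\theta.
\]
Here $\phi$ is the standard maximally entangled vector of two $N$-qubit registers. For (i), take the least admissible $N$ with $2^N\geq\lambda$.

\emph{Registers and program.} Take one copy $(H_L^{a},V^{a},X^{a},\cH_R^{a},Y^{a})$ of the given tester for each leaf $a\in\{0,1\}^N$ of a binary tree. On the left, add the register $S$. At each node $u$, add an $N$-qubit register $A_u$ and an $n$-qubit register $B_u$, except that at the leaves we set $B_a:=X^{a}$. On the right, add an $N$-qubit register $A'$. Consider the following program on the left.
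\begin{enumerate}
\item Idle.
\item Apply $U$ to $SA_\emptyset$.
\item Idle.
\item Apply $U^*$ to $SA_\emptyset$.
\item Descend from the root. At a node $u$ of depth $j$, test whether qubit $j+1$ of $A_u$ has the value $b\in\{0,1\}$. If so, swap qubits $j+2,\ldots,N$ of $A_u$ with those of $A_{ub}$, and continue at $ub$.
\item Ascend from the leaf to the root, swapping $B_{ub}$ with $B_u$ along each edge.
\item Idle.
\end{enumerate}
If $A_\emptyset$ holds $a$, stages 5 and 6 move $X^{a}$ to $B_\emptyset$.

The flow chart of the program is a layered directed graph, with one vertex for each two-qubit gate, test, or idle step. It branches only at the pairs of tests in stage 5, and all in- and out-degrees are at most two. A tested qubit is not touched by later steps. Choose the idle stages so that each occupies a quarter of the $T$ layers. Then $n\leq T\leq(N+n)^{O(1)}$.

\emph{The Hamiltonian.} Give each vertex $v$ other than the source a clock qubit, which records whether $v$ is marked. The source counts as marked. Add a unit penalty for each marked vertex with no marked predecessor, and for each marked test whose tested qubit has the wrong value. In the kernel of the penalties, the marked vertices form a single path from the source. For each $v$ other than the source, add the term
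\[
\tfrac12E_v\bigl(I-\kb{1}{0}_v\otimes G_v-\kb{0}{1}_v\otimes G_v^*\bigr).
\]
Here $G_v$ is the gate at $v$, which is the identity for tests and idle steps. The projection $E_v$ requires that some predecessor of $v$ be marked, that no successor be marked, and, if $v$ is a test, that the test be passed. Each of these terms is positive and acts on at most $7$ qubits. Let $H_{\mathrm{clock}}$ be the sum of the penalties and these terms.

For $0\leq t<T$, let $W_t$ be the isometry that runs the program up to layer $t$ and records the path in the clock. The kernel of the penalties is the orthogonal sum of the ranges of the $W_t$. It is invariant under $H_{\mathrm{clock}}$, which acts on it as the path Laplacian $\frac12\sum_{t\geq1}(W_t-W_{t-1})(W_t-W_{t-1})^*$. Hence, with $W:=T^{-1/2}\sum_tW_t$ and $P:=WW^*$,
\[
H_{\mathrm{clock}}W=0,\qquad I-P\leq T^2H_{\mathrm{clock}}.
\]

Let $m_a$ be the projection onto the marked state of the test that leads to the leaf $a$. Let $H_{\mathrm{copies}}$ be $\sum_aH_L^{a}$, with each term that meets $X^{a}$ multiplied by $I-m_a$. The new left Hamiltonian is
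\[
H_L':=(H_{\mathrm{clock}}+H_{\mathrm{copies}})/(C_1T).
\]
It has $g\leq1$ for a suitable absolute constant $C_1$.

The new port consists of $S$, $B_\emptyset$, and the clock qubits of the first vertices of stages 2, 3, 4, and 7. On these four qubits, let $F_1,F_2,F_3$ project onto $0000$, $1100$, and $1111$. They detect the three idle stages. Let $|+\rangle$ be the uniform superposition on $S$, and let $\overline U$ act on $SA'$. Define $V':=\sum_iF_i\otimes V_i$, where
\[
V_1:=I-\kb{+}{+}_S,\qquad
V_2:=\overline U^{\,*}V_1\overline U,\qquad
V_3:=\sum_b\kb{b}{b}_{A'}\otimes(V\text{ acting on }B_\emptyset\text{ and }\cH_R^{b}).
\]
Then $0\leq V'\leq I$. Property (a) holds because no term of $H_{\mathrm{copies}}$ meets the new port.

For (b), apply $W$ to the product of $|+\rangle_S$, $\phi_{A_\emptyset A'}$, and a zero-energy vector of each copy. The port $X^{a}$ is moved only when $m_a=1$, so $H_{\mathrm{copies}}$ annihilates the result. So does $V'$, because $\phi$ is invariant under $U_s\otimes\overline{U_s}$ and its two addresses agree.

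\emph{Property (c).} Put
\[
Y_1:=\operatorname{avg}_a(I-m_a)Y^{a},\qquad Y':=\tfrac12(I-P+Y_1),\qquad O:=Y_1+V'.
\]
Since $2^N\geq\lambda$, we have $Y_1\leq H_{\mathrm{copies}}$. Hence $Y'\leq C_1T^3H_L'$, which gives the bound on $\lambda'$.

Write $\hat Y:=\operatorname{avg}_aY^{a}$ and $\hat V:=\operatorname{avg}_aV^{a}$. Let $\tilde V_i:=W_t^*V_iW_t$ for $t$ in the $i$-th idle stage. The operator $O$ is positive and diagonal in the clock, so
\[
W^*OW\geq\tfrac14(\hat Y+\tilde V_1+\tilde V_2+\tilde V_3).
\]
Let $\Pi:=\kb{+}{+}_S\otimes\kb{\phi}{\phi}$. The projections $I-\tilde V_1$ and $I-\tilde V_2$ dominate $\Pi$, and by the expander property their product is within $\theta$ of $\Pi$. Therefore
\[
\tilde V_1+\tilde V_2\geq(1-\theta)(I-\Pi).
\]

For a positive operator $D$ and a projection $Q$, we have $QDQ\leq2D+2\|D\|(I-Q)$. We use this twice. Since $\Pi\tilde V_3\Pi=\Pi\hat V$, it gives $\hat V\leq2\tilde V_3+3(I-\Pi)$. It also gives $POP\leq8(Y'+V')$. Altogether,
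\begin{equation}\label{eq_sound}
W(\hat Y+\hat V)W^*\leq\frac{96}{1-\theta}(Y'+V'),\qquad
W(I-\Pi)W^*\leq\frac{96}{1-\theta}(Y'+V').
\end{equation}

Let $\psi$ be a unit vector of Schmidt rank at most $K$, and put $x:=\langle\psi,(Y'+V')\psi\rangle$. The vector $\chi:=W^*\psi$ has Schmidt rank at most $K$, and $\|\chi\|^2\geq1-2x$. Expand $\chi$ in a product basis of all registers outside the copy $a$. Every component has Schmidt rank at most $K$, so (c) for that copy gives $\langle\chi,(Y^{a}+V^{a})\chi\rangle\geq\eta\|\chi\|^2$. Averaging over $a$ and using \eqref{eq_sound}, we obtain $x\geq(1-\theta)\eta/98$. This proves (i).

For (ii), run the same construction on a single qubit with $H_L=V=Y=0$, and take the least admissible $N$ with $2^N\geq2K$. A vector $\chi$ of Schmidt rank at most $K$ satisfies $\langle\chi,\Pi\chi\rangle\leq2^{-N}K\|\chi\|^2\leq\|\chi\|^2/2$. The second inequality in \eqref{eq_sound} then gives $x\geq(1-\theta)/196$.
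\end{proof}

\begin{thebibliography}{99}

\bibitem{Abrahamsen} N.~Abrahamsen, \emph{A polynomial-time algorithm for ground states of spin trees}, arXiv:1907.04862.

\bibitem{AHLNSV} D.~Aharonov, A.~W.~Harrow, Z.~Landau, D.~Nagaj, M.~Szegedy, and U.~Vazirani, \emph{Local tests of global entanglement and a counterexample to the generalized area law}, Proc.\ FOCS 2014; arXiv:1410.0951.

\bibitem{AAG} A.~Anshu, I.~Arad, and D.~Gosset, \emph{An area law for 2D frustration-free spin systems}, Proc.\ STOC 2022.

\bibitem{AHS} A.~Anshu, A.~W.~Harrow, and M.~Soleimanifar, \emph{Entanglement spread area law in gapped ground states}, Nature Phys.\ \textbf{18} (2022), 1362.

\bibitem{AKLV} I.~Arad, A.~Kitaev, Z.~Landau, and U.~Vazirani, \emph{An area law and sub-exponential algorithm for 1D systems}, arXiv:1301.1162.

\bibitem{AKL} I.~Arad, T.~Kuwahara, and Z.~Landau, \emph{Connecting global and local energy distributions in quantum spin models on a lattice}, J.\ Stat.\ Mech.\ (2016), 033301.

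\bibitem{ALVV} I.~Arad, Z.~Landau, U.~Vazirani, and T.~Vidick, \emph{Rigorous RG algorithms and area laws for low energy eigenstates in 1D}, Commun.\ Math.\ Phys.\ \textbf{356} (2017), 65.

\bibitem{BST} A.~Ben-Aroya, O.~Schwartz, and A.~Ta-Shma, \emph{Quantum expanders: motivation and constructions}, Theory Comput.\ \textbf{6} (2010), 47.

\bibitem{Blackadar} B.~Blackadar, \emph{Operator Algebras: Theory of $C^*$-Algebras and von Neumann Algebras}, Springer, 2006.

\bibitem{BR} O.~Bratteli and D.~W.~Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics}, vols.\ 1 and 2, 2nd ed., Springer, 1987 and 1997.

\bibitem{CE} M.-D.~Choi and E.~G.~Effros, \emph{Nuclear $C^*$-algebras and injectivity: the general case}, Indiana Univ.\ Math.\ J.\ \textbf{26} (1977), 443.

\bibitem{Connes} A.~Connes, \emph{Classification of injective factors}, Ann.\ of Math.\ \textbf{104} (1976), 73.

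\bibitem{GLM} V.~Giovannetti, S.~Lloyd, and L.~Maccone, \emph{Quantum random access memory}, Phys.\ Rev.\ Lett.\ \textbf{100} (2008), 160501.

\bibitem{Hastings} M.~B.~Hastings, \emph{An area law for one-dimensional quantum systems}, J.\ Stat.\ Mech.\ (2007), P08024.

\bibitem{SIE} D.~Kim, Y.~Kimura, H.~Mackay, Y.~Mitsuhashi, H.~Nishikawa, C.~Rubiliani, C.~Shang, A.~Ukai, and T.~Kuwahara, \emph{Spectral small-incremental-entangling: breaking quasi-polynomial complexity barriers in long-range interacting systems}, arXiv:2509.12014.

\bibitem{KK} D.~Kim and T.~Kuwahara, \emph{Collectivity limits quantum entanglement}, arXiv:2609.36113.

\bibitem{KSV} A.~Yu.~Kitaev, A.~H.~Shen, and M.~N.~Vyalyi, \emph{Classical and Quantum Computation}, American Mathematical Society, 2002.

\bibitem{KS} T.~Kuwahara and K.~Saito, \emph{Area law of noncritical ground states in 1D long-range interacting systems}, Nature Commun.\ \textbf{11} (2020), 4478.

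\bibitem{LYZZ} R.~Liu, J.~Yi, S.~Zhou, and L.~Zou, \emph{Entanglement area law and Lieb-Schultz-Mattis theorem in long-range interacting systems, and symmetry-enforced long-range entanglement}, arXiv:2405.14929.

\bibitem{Matsui08} T.~Matsui, \emph{On spectral gap, U(1) symmetry and split property in quantum spin chains}, arXiv:0808.1537.

\bibitem{Matsui13} T.~Matsui, \emph{Boundedness of entanglement entropy and split property of quantum spin chains}, Rev.\ Math.\ Phys.\ \textbf{25} (2013), 1350017.

\bibitem{NW} A.~Natarajan and J.~Wright, \emph{NEEXP is contained in MIP$^*$}, Proc.\ FOCS 2019.

\bibitem{OpenAI} OpenAI, \emph{A two-dimensional area law from a global spectral gap}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Pisier} G.~Pisier, \emph{Quantum expanders and geometry of operator spaces}, J.\ Eur.\ Math.\ Soc.\ \textbf{16} (2014), 1183.

\bibitem{SW} V.~B.~Scholz and R.~F.~Werner, \emph{Tsirelson's problem}, arXiv:0812.4305.

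\bibitem{Takesaki} M.~Takesaki, \emph{Theory of Operator Algebras I}, Springer, 1979.

\bibitem{Ukai} A.~Ukai, \emph{Volume-independent spectral stability of energy-truncated effective Hamiltonians in quantum spin systems}, arXiv:2605.07410.

\bibitem{Wassermann} S.~Wassermann, \emph{$C^*$-algebras associated with groups with Kazhdan's property T}, Ann.\ of Math.\ \textbf{134} (1991), 423.

\end{thebibliography}

\end{document}
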